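\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{On the Unbounded Solutions of Fourth-order Obstacle Problems with Constant Coefficients}
\author{Claude}
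\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the obstacle problem for fourth-order elliptic operators with constant coefficients. For the biharmonic operator, Frehse proved in 1973 that solutions are $C^{1,1}$ in every dimension. We show that for general operators even local boundedness fails. With zero obstacle and no load, we construct in $\bR^n$ solutions which are homogeneous of any prescribed degree $\gamma$ with $4-\lfloor n/2\rfloor<\gamma<2$. Thus solutions need not be $C^{1,1}$ for $n\ge6$, Lipschitz for $n\ge 8$, or bounded for $n\ge10$, and the classical $W^{3,2}$ estimate admits no improvement to $W^{3,t}$, $t>2$, valid in all dimensions. For the operators invariant under rotations about an axis, we prove that $C^{1,1}$ regularity holds in all dimensions exactly when the operator is a product of two real second-order operators.
\end{abstract}

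{\bf AMS Subject Classification:} 35J86; 35J30; 35B65; 35R35

{\bf Keywords:} obstacle problem, fourth-order elliptic operator, anisotropic plate, singular minimizer, hypergeometric function.

\section{Introduction}

Let $\cO\subset\bR^n$ be a bounded open set, and let $P(\xi)=a^{ijkl}\xi_i\xi_j\xi_k\xi_l$ be a real quartic form which is positive for $\xi\ne0$. Repeated indices are summed. The subject of this paper is the obstacle problem
\begin{equation}\label{OP}
\left\{\begin{aligned}
&P(\partial)u=\mu\ge0\quad\text{in }\cO;\\
&u\ge\psi\quad\text{in }\cO;\\
&\int_\cO(u-\psi)\,d\mu=0.\qquad\text{(complementarity condition)}
\end{aligned}\right.
\end{equation}
The obstacle $\psi$ is a given smooth function, and the reaction $\mu$ is an unknown Radon measure. Solutions are understood in the variational sense of Definition \ref{def-sol}. For $n=2$, problem \eqref{OP} describes a homogeneous, possibly anisotropic, plate lying above a rigid body.

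For scalar operators of second order, solutions of the obstacle problem are $C^{1,1}$ in every dimension (see \cite{Frehse72,BK}). The regularity theory in order four began with Frehse, who obtained an interior $W^{3,2}$ estimate in \cite{Frehse71} and then proved in \cite{Frehse73} that, for $P(\partial)=\Delta^2$, solutions are $C^{1,1}$ in every dimension. Caffarelli and Friedman \cite{CF} approached the biharmonic problem through potential theory and proved $C^2$ regularity in the plane. Later work has treated two obstacles \cite{CFT}, thin obstacles for polyharmonic operators \cite{Schild}, non-quadratic energies in the plane \cite{BF}, and the free boundary \cite{Aleksanyan}.

The two theorems of Frehse rest on different grounds. The $W^{3,2}$ estimate comes from difference quotients and needs only ellipticity, but it yields continuity only for $n\le5$. The $C^{1,1}$ estimate uses a sign property of the biharmonic fundamental solution. For a general $P$ the fundamental solution may change sign (see \cite{MN,Davies,GRS}), and the argument breaks down. As far as we know, it has remained open whether Frehse's $C^{1,1}$ theorem holds for all constant-coefficient operators, and even whether the solutions are always locally bounded.

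We answer both questions in the negative. The simplest example can be checked by hand: in $\bR^{13}=\bR^9\times\bR^4$, the unbounded function
\begin{equation}\label{ex}
w(y,z)=\frac{(|y|^2-|z|^2)_+^3}{|y|^7}\quad\text{solves \eqref{OP} with }\psi=0\text{ and }
P(\partial)=8\Delta_y^2-12\Delta_y\Delta_z+5\Delta_z^2 .
\end{equation}
More generally, for $n\ge6$ and $4-\lfloor n/2\rfloor<\gamma<2$, we find an operator with a nontrivial solution homogeneous of degree $\gamma$ (Theorem \ref{thm-main}). In particular, there are unbounded solutions in every dimension $n\ge10$. All these solutions minimize a uniformly convex quadratic functional of the Hessian.

The loss of regularity is not confined to operators far from $\Delta^2$. Consider
$$
\Delta_y^2+2\cos\theta\,\Delta_y\partial_z^2+\partial_z^4,\qquad (y,z)\in\bR^{n-1}\times\bR,\quad 0<\theta<\pi .
$$
We prove that all solutions are $C^{1,1}$ if $(n-1)\theta<2\pi$, and that some solution is not $C^{1,1}$ if $(n-3)\theta>2\pi$ (Theorem \ref{thm-axial}). Hence, for every $a>0$, Frehse's theorem fails for $\Delta^2+a\partial_{x_n}^4$ in all large dimensions.

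Our method is to prescribe the reaction $\mu$ first, as a single layer on the cone $|y|=|z|$, and to choose the operator afterwards. The layer is encoded by a hypergeometric series, and the characteristic roots of $P$ are placed at a pair of its complex zeros. This choice makes the potential of $\mu$ vanish on one side of the cone. The main difficulty is to show that the potential is nonnegative on the other side, since no maximum principle is available. We obtain this from a division lemma with a positive kernel.

Two lines of earlier work are close to ours. De Giorgi \cite{DG} and Maz'ya \cite{Mazya68} found homogeneous singular solutions of linear systems and higher-order equations with discontinuous coefficients. Maz'ya and Nazarov \cite{MN} (see also \cite{Mazya02}) showed that the vertex of a thin cone can be an irregular point for the Dirichlet problem for $\Delta^2+a\partial_{x_n}^4$ when $n\ge8$, and the threshold $(n-3)\arctan\sqrt a=2\pi$ already appears in their work. There the cone is given in advance, and the reaction contains a double layer, so it is not a measure. In \eqref{OP} all the data are smooth, the cone is a free boundary, and both $u-\psi$ and $\mu$ must be nonnegative.

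Section 2 fixes the notation and the assumptions. Section 3 collects three tools: a calculus for homogeneous measures, the division lemma, and the location of hypergeometric zeros. The singular solutions are built in Section 4. Section 5 gives a sufficient condition for $C^{1,1}$ regularity, applies both results to axially symmetric operators, and lists the dimensions that we leave undecided.

\section{Preliminaries}

We take $a^{ijkl}=a^{klij}$ and put
$$
\cE(u,\varphi)=\int_\cO a^{ijkl}\partial_{ij}u\,\partial_{kl}\varphi\,dx .
$$
For $\varphi\in W^{2,2}_0(\cO)$ this equals $\langle P(\partial)u,\varphi\rangle$, so it depends on the coefficients only through $P$. The standing assumption is the following.

\medskip
$(\mathcal A1)$ {\it $P$ is a real quartic form, positive on $\bR^n\setminus\{0\}$, and $\psi\in C^{1,1}_{loc}(\cO)$.}

\begin{defn}\label{def-sol}
A function $u\in W^{2,2}(\cO)$ is a solution of \eqref{OP} if $u\ge\psi$ a.e. and $\cE(u,\varphi)\ge0$ for every $\varphi\in W^{2,2}_0(\cO)$ with $u+\varphi\ge\psi$ a.e.
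\end{defn}

By Plancherel's identity, $\cE$ is coercive on $W_0^{2,2}(\cO)$. A solution is therefore the unique minimizer of $\cE(v,v)$ among the functions $v\in u+W^{2,2}_0(\cO)$ with $v\ge\psi$.

\begin{rmk}\label{rmk-cyl}
Write $x=(x',x'')$, and let $u(x')$ be a solution in $\cO'$ for the form $P(\xi',0)$ and the obstacle $\psi(x')$. Then $u$ is also a solution for $P$ in $\cO'\times\cO''$, for every bounded open set $\cO''$. Indeed, if $\varphi$ is admissible in the product, then its mean $\bar\varphi$ over $x''\in\cO''$ is admissible in $\cO'$, and $\cE(u,\varphi)=|\cO''|\,\cE'(u,\bar\varphi)\ge0$, where $\cE'$ is the bilinear form on $\cO'$.
\end{rmk}

Complex powers are taken on the principal branch, and $(a)_k=a(a+1)\cdots(a+k-1)$. For $r,s>0$, let $\beta_{r,s}$ be the probability measure on $[0,1]$ with density proportional to $t^{r-1}(1-t)^{s-1}$. Its moments are
\begin{equation}\label{beta}
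\int t^j\,d\beta_{r,s}(t)=\frac{\Gamma(r+s)\,\Gamma(r+j)}{\Gamma(r)\,\Gamma(r+s+j)},\qquad j\ge0 .
\end{equation}
Let $F(a,r;c;\tau)=\sum_{k\ge0}\frac{(a)_k(r)_k}{(c)_k\,k!}\tau^k$ be the hypergeometric function. We use Euler's two formulas (see \cite[15.6.1 and 15.8.1]{NIST}): for $a\in\bR$, $r,s>0$ and $\tau\in\bC\setminus[1,\infty)$,
\begin{equation}\label{euler}
F(a,r;r+s;\tau)=\int(1-t\tau)^{-a}\,d\beta_{r,s}(t)=(1-\tau)^{s-a}F(r+s-a,s;r+s;\tau).
\end{equation}
The choice $a=r+s$, $\tau=1-U/V$ gives
\begin{equation}\label{feyn}
U^{-r}V^{-s}=\int\big(tU+(1-t)V\big)^{-r-s}\,d\beta_{r,s}(t),\qquad U,V>0 .
\end{equation}

In Sections 3 and 4 we write $x=(y,z)\in\bR^p\times\bR^q$ with $p+q=n$, denote the dual variables by $\xi=(\eta,\zeta)$, and set
$$
\cC=\{x\ne0:\ |z|=|y|\},\qquad \cD=\{x\ne0:\ |z|\le|y|\}.
$$
The dimensions $p,q$ and the degree $\gamma\in\bR$ are subject to a second assumption.

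\medskip
$(\mathcal A2)$ {\it $\gamma<2$, $\ p+\gamma>6$, $\ q+\gamma>2$.}
\medskip

\noindent We abbreviate
$$
c=\frac q2,\qquad b=1-\frac\gamma2,\qquad \sigma=c-b,\qquad \nu=\frac{p+\gamma}2-2 .
$$
Then $(\mathcal A2)$ says that $b>0$, $\nu>1$ and $\sigma>0$. It implies $n\ge6$ and $\gamma>4-n/2$. By \eqref{euler}, the two functions
\begin{align}
G(\tau)&:=F(-\nu,b;c;\tau)=\int(1-t\tau)^{\nu}\,d\beta_{b,\sigma}(t),\label{G}\\
H(\tau)&:=F(\nu+c,\sigma;c;\tau)=\int(1-t\tau)^{-\nu-c}\,d\beta_{\sigma,b}(t)\label{H}
\end{align}
are related by
\begin{equation}\label{GH}
H(\tau)=(1-\tau)^{-\nu-\sigma}G(\tau),\qquad\tau\in\bC\setminus[1,\infty).
\end{equation}
Finally, to each $\kappa\in\bC\setminus\bR$ we attach
$$
\Pi_\kappa(\tau)=(\tau-\kappa)(\tau-\bar\kappa),\qquad
P_\kappa(\xi)=|\zeta|^4-2\re\kappa\,|\eta|^2|\zeta|^2+|\kappa|^2|\eta|^4 .
$$

\begin{rmk}\label{rmk-convex}
We have $P_\kappa(\xi)=Q(|\eta|^2,|\zeta|^2)$, where $Q$ is a positive definite quadratic form on $\bR^2$. In particular $P_\kappa$ satisfies $(\mathcal A1)$. For small $\eps>0$ the form $Q_\eps(X,Z)=Q(X,Z)-\eps(X+Z)^2$ is still positive definite. So $P_\kappa(\partial)$ is the Euler--Lagrange operator of the uniformly convex energy
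$$
\frac12\int\Big(\eps|D^2u|^2+Q_\eps(\Delta_yu,\Delta_zu)\Big)\,dx .
$$
\end{rmk}

\section{Auxiliary results}

\subsection{Homogeneous measures and their series}

Let $\sT$ be the space of distributions on $\bR^n\setminus\{0\}$ which are supported in $\cD$ and invariant under $O(p)\times O(q)$. An element of $\sT$ can be applied to $\chi(|y|^2)|z|^{2k}$ for $\chi\in C_c^\infty(0,\infty)$, because the support of this function meets $\cD$ in a compact set. For $\ell\in\bR$ and integers $k\ge0$, put
$$
N_k(\ell)=\frac{k!\,\Gamma(k+c)}{\Gamma\big(k+\frac{n+\ell}2\big)\,\Gamma\big(k+c+1+\frac\ell2\big)} .
$$

\begin{defn}
We say that $T\in\sT$ has the series $\sum_{k\ge0}d_k\tau^k$ in degree $\ell$ if, for all $k\ge0$ and $\chi\in C_c^\infty(0,\infty)$,
$$
\big\langle T,\chi(|y|^2)|z|^{2k}\big\rangle=d_k\,N_k(\ell)\int_0^\infty\chi(R)R^{k+\frac{n+\ell}2-1}\,dR .
$$
\end{defn}

The factors $N_k(\ell)$ are chosen so that the partial Laplacians act by multiplication.

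\begin{lem}\label{lem-series}
(i) Two elements of $\sT$ with the same series in the same degree are equal.

(ii) If $T$ has the series $D(\tau)$ in degree $\ell$, then $\Delta_yT$ and $\Delta_zT$ have the series $4D(\tau)$ and $4\tau D(\tau)$, respectively, in degree $\ell-2$. Hence $P_\kappa(\partial)T$ has the series $16\,\Pi_\kappa(\tau)D(\tau)$ in degree $\ell-4$.
\end{lem}

\begin{proof}
(i) The difference $T$ annihilates all the functions $\chi(|y|^2)|z|^{2k}$. Let $\chi_1\in C_c^\infty(\bR^p\setminus\{0\})$, and let $\pi$ be a polynomial in $(y,z)$. The average of $\chi_1\pi$ over $O(p)\times O(q)$ is a finite sum of functions of the first kind, so $\langle T,\chi_1\pi\rangle=0$. Polynomials approximate smooth functions, together with their derivatives, uniformly on compact sets. Thus $\langle T,\chi_1\varphi\rangle=0$ for every smooth $\varphi$. Since $\cD$ does not meet $\{y=0\}$, we get $T=0$.

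(ii) We have $\Delta_y\chi(|y|^2)=4R\chi''(R)+2p\chi'(R)$ with $R=|y|^2$, and
$$
\int_0^\infty(4R\chi''+2p\chi')R^j\,dR=4j\Big(j+1-\frac p2\Big)\int_0^\infty\chi R^{j-1}\,dR .
$$
For $j=k+\frac{n+\ell}2-1$ we have $j+1-\frac p2=k+c+\frac\ell2$, and so
$$
j\Big(j+1-\frac p2\Big)N_k(\ell)=N_k(\ell-2).
$$
This is the rule for $\Delta_y$. The rule for $\Delta_z$ follows from $\Delta_z|z|^{2k}=4k(k+c-1)|z|^{2k-2}$ and
$$
k(k+c-1)N_{k-1}(\ell)=N_k(\ell-2),\qquad k\ge1 .\qedhere
$$
\end{proof}

Given a finite positive measure $\fm$ on $[0,1]$, define
$$
\langle T_\ell[\fm],\varphi\rangle=\int_0^\infty\!\!\int_{[0,1]}\bar\varphi(R,Rt)\,R^{\frac{n+\ell}2-1}\,d\fm(t)\,dR ,
$$
where $\bar\varphi(R,S)$ is the mean of $\varphi$ over $\{|y|^2=R,\ |z|^2=S\}$. Then $T_\ell[\fm]\in\sT$ is a positive Radon measure on $\bR^n\setminus\{0\}$, homogeneous of degree $\ell$ as a distribution. It has the series $\sum d_k\tau^k$ in degree $\ell$ precisely when
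\begin{equation}\label{moment}
\int t^k\,d\fm(t)=d_k\,N_k(\ell)\quad\text{for all }k\ge0 .
\end{equation}
In the notation of Section 2,
\begin{equation}\label{Nk}
N_k(\gamma)=\frac{k!\,\Gamma(k+c)}{\Gamma(k+\nu+c+2)\,\Gamma(k+\sigma+2)},\qquad
N_k(\gamma-4)=\frac{k!\,\Gamma(k+c)}{\Gamma(k+\nu+c)\,\Gamma(k+\sigma)} .
\end{equation}

\begin{lem}\label{lem-layer}
Under $(\mathcal A2)$, the single layer $\mu_\gamma:=|x|^{\gamma-3}\,\cH^{n-1}|_\cC$ has the series $C_0H(\tau)$ in degree $\gamma-4$, with a constant $C_0>0$.
\end{lem}

\begin{proof}
By invariance and homogeneity, $\mu_\gamma$ is a positive multiple of $T_{\gamma-4}[\delta_1]$. By \eqref{moment} and \eqref{Nk}, the coefficients of the series of the latter are
$$
\frac1{N_k(\gamma-4)}=\frac{\Gamma(\nu+c)\Gamma(\sigma)}{\Gamma(c)}\cdot\frac{(\nu+c)_k(\sigma)_k}{(c)_k\,k!}.\qedhere
$$
\end{proof}

\subsection{A division lemma}

The next lemma says that a pair of complex zeros can be divided out of an Euler integral without destroying its positivity, provided that the phase of the integrand makes at most one full turn.

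\begin{lem}\label{lem-div}
Let $\lambda\in\bR\setminus[0,1]$, let $\beta=\beta_{r,s}$ for some $r,s>0$, and put $f(\tau)=\int(1-t\tau)^\lambda\,d\beta(t)$. Suppose that $\kappa\in\bC\setminus\bR$ satisfies
$$
f(\kappa)=0\quad\text{and}\quad|\lambda\arg(1-\kappa)|\le2\pi .
$$
Then there is a continuous function $\omega\ge0$ on $[0,1]$ such that
$$
\frac{f(\tau)}{\Pi_\kappa(\tau)}=\int_0^1(1-t\tau)^{\lambda-2}\,\omega(t)\,dt,\qquad-1<\tau<1 .
$$
\end{lem}

\begin{proof}
Put $a(t)=|1-\kappa t|^2>0$, and define
$$
Lg=a\,g''-(\lambda-1)\,a'g'+\lambda(\lambda-1)|\kappa|^2g .
$$
Since $a\tau^2+a'\tau(1-t\tau)+|\kappa|^2(1-t\tau)^2=\Pi_\kappa(\tau)$, we have
\begin{equation}\label{Lid}
L\big[(1-t\tau)^\lambda\big]=\lambda(\lambda-1)\,\Pi_\kappa(\tau)\,(1-t\tau)^{\lambda-2}.
\end{equation}
In particular, $\phi(t)=(1-\kappa t)^\lambda$ solves $L\phi=0$. Its phase $\Phi(t)=\lambda\arg(1-\kappa t)$ has the derivative $-\lambda\im\kappa/a(t)$. As $f(\bar\kappa)=0$ too, we may replace $\kappa$ by $\bar\kappa$ and assume that $\Phi'>0$. Then $0<\Phi(1)-\Phi(0)\le2\pi$, and the kernel of $L$ is spanned by $\re\phi$ and $\im\phi$. The hypothesis $f(\kappa)=0$ means that $\beta$ annihilates this kernel.

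Define
$$
E(v,t)=\frac{|\phi(v)|\,\sin\big(\Phi(v)-\Phi(t)\big)}{a(t)\,|\phi(t)|\,\Phi'(t)},\qquad v,t\in[0,1].
$$
For fixed $t$, the function $E(\cdot,t)$ lies in the kernel of $L$, with $E(t,t)=0$ and $\partial_vE(t,t)=1/a(t)$. By variation of constants, for each $g\in C^2[0,1]$ the function $g(v)-\int_0^vE(v,t)Lg(t)\,dt$ lies in the kernel of $L$. Integrating it against $\beta$, we obtain
\begin{equation}\label{dual}
\int g\,d\beta=\int_0^1Lg(t)\,\omega_0(t)\,dt,
\end{equation}
where
$$
\omega_0(t):=\int_t^1E(v,t)\,d\beta(v)=-\int_0^tE(v,t)\,d\beta(v).
$$
The two expressions agree because $\beta$ annihilates $E(\cdot,t)$. The first is nonnegative if $\Phi(1)-\Phi(t)\le\pi$, and the second is nonnegative if $\Phi(t)-\Phi(0)\le\pi$. For each $t$ at least one of these inequalities holds, so $\omega_0\ge0$. Now take $g(t)=(1-t\tau)^\lambda$ in \eqref{dual}, use \eqref{Lid}, and set $\omega=\lambda(\lambda-1)\omega_0\ge0$.
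\end{proof}

\subsection{Non-real zeros of $G$}

The counting of hypergeometric zeros is a classical subject (see \cite{VV}). We prove the two facts that we need.

\begin{lem}\label{lem-zero1}
If $(\mathcal A2)$ holds and $\nu<2$, then $G$ has a zero in the upper half-plane.
\end{lem}

\begin{proof}
By \eqref{G}, the function $G$ extends continuously from the upper half-plane to the real axis. It is positive on $(-\infty,1]$. For $\tau>1$ its boundary value satisfies
$$
\im G(\tau)=-\sin(\pi\nu)\int_{1/\tau}^1(t\tau-1)^\nu\,d\beta_{b,\sigma}(t)>0,
$$
because $1<\nu<2$. Moreover, as $|\tau|\to\infty$,
\begin{equation}\label{asym}
\frac{G(\tau)}{(-\tau)^\nu}=\int\Big(t-\frac1\tau\Big)^\nu d\beta_{b,\sigma}(t)\longrightarrow\int t^\nu\,d\beta_{b,\sigma}(t)>0
\end{equation}
uniformly in the closed half-plane, where $\arg(-\tau)\in[-\pi,0]$.

Follow the boundary of the upper half-disc of large radius $\varrho$. Along $[-\varrho,\varrho]$ the argument of $G$ starts at $0$ and stays in $[0,\pi)$. By \eqref{asym} it ends at $2\pi-\pi\nu+o(1)$. Along the semicircle it increases by $\pi\nu+o(1)$. The total increase is $2\pi$, so there is one zero inside.
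\end{proof}

\begin{lem}\label{lem-zero2}
Let $q=1$, $p=n-1$, $n\ge6$ and $\frac{2\pi}{n-3}<\theta<\pi$. Then there are $\gamma\in(1,2)$ and $\rho>0$ such that $G(-\rho e^{i\theta})=0$.
\end{lem}

\begin{proof}
Assumption $(\mathcal A2)$ holds for all $\gamma\in(1,2)$, with
$$
\nu=\frac{n-5+\gamma}2,\qquad b=1-\frac\gamma2,\qquad\sigma=\frac{\gamma-1}2 .
$$
We write $G_\gamma$ for $G$ and $\beta^\gamma$ for $\beta_{b,\sigma}$. As $\gamma\downarrow1$, the measure $\beta^\gamma$ converges weakly to $\beta^1:=\delta_1$. So the family extends continuously to $G_1(\tau)=(1-\tau)^{(n-4)/2}$. Let $\Sigma=\{-\rho e^{i\vartheta}:\rho\ge0,\ |\vartheta|\le\theta\}$, and suppose that the assertion is false.

\textbf{Step 1.} Since $G_\gamma(0)=1$ and $G_\gamma(\bar\tau)=\overline{G_\gamma(\tau)}$, no $G_\gamma$ with $\gamma\in[1,2)$ vanishes on $\partial\Sigma$. For each $\gamma_0<2$, the limit \eqref{asym} is uniform in $\tau\in\Sigma$ and $\gamma\in[1,\gamma_0]$, so the zeros in $\Sigma$ stay bounded for these $\gamma$. By Rouch\'e's theorem, the number of zeros in $\Sigma$ does not depend on $\gamma\in[1,2)$. It is zero, since $G_1$ has no zero in $\Sigma$.

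\textbf{Step 2.} Now let $\gamma\uparrow2$. Then $b\to0$ and $\nu\to\nu_*=\frac{n-3}2\ge\frac32$. By \eqref{beta}, the moments $\int t^j\,d\beta^\gamma$ are comparable to $b$, uniformly for $j$ in compact subsets of $(0,\infty)$. Define $\Lambda>0$ by $\Lambda^\nu\int t^\nu\,d\beta^\gamma=1$, so that $\Lambda^\nu$ is comparable to $1/b$. For $Z$ in a compact subset of $\bC\setminus(-\infty,0]$ and all $s\ge0$,
$$
\big|(1+sZ)^\nu-1-s^\nu Z^\nu\big|\le C\,(s+s^{\nu-1}),
$$
as one sees by treating $s\le1$ and $s\ge1$ separately. Taking $s=\Lambda t$ and integrating against $\beta^\gamma$, we get
$$
\big|G_\gamma(-\Lambda Z)-1-Z^\nu\big|\le Cb\,(\Lambda+\Lambda^{\nu-1})\le C\,(\Lambda^{1-\nu}+\Lambda^{-1})\longrightarrow0 .
$$
The limit $1+Z^{\nu_*}$ vanishes at $Z=e^{2\pi i/(n-3)}$, and $\frac{2\pi}{n-3}<\theta$. By Hurwitz's theorem, $G_\gamma$ has a zero inside $\Sigma$ for $\gamma$ close to $2$. This contradicts Step 1.
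\end{proof}

\section{Existence of singular solutions}

\subsection{From a zero of $G$ to a solution of \eqref{OP}}

\begin{prop}\label{prop-main}
Assume $(\mathcal A2)$, and let $\kappa\in\bC\setminus\bR$ be a zero of $G$. Suppose that one of the following conditions holds:

(a) $\nu\le2$;

(b) $\gamma>-2$ and $(\nu+c)\,|\arg(1-\kappa)|\le2\pi$.

\noindent Then there is a function $w\in C^2(\bR^n\setminus\{0\})\cap W^{2,2}_{loc}(\bR^n)$, homogeneous of degree $\gamma$, such that
\begin{equation}\label{w}
w\ge0,\qquad w=0\ \text{ for }|z|\ge|y|,\qquad P_\kappa(\partial)w=\mu_\gamma\ \text{ in }\bR^n\setminus\{0\}.
\end{equation}
This function is not identically zero, and it solves \eqref{OP} with $P=P_\kappa$ and $\psi=0$ in every bounded open set.
\end{prop}

\begin{proof}
Let $\sum d_k\tau^k$ be the Taylor series of $H/\Pi_\kappa$ at the origin.

\textbf{Step 1.} We show that $m_k:=d_kN_k(\gamma)$ is the moment sequence of a finite positive measure $\fm$ on $[0,1]$. A product of two such moment sequences is again one, since it corresponds to the image of the product measure under $(t,t')\mapsto tt'$.

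Assume (a). Then $\nu|\arg(1-\kappa)|<2\pi$, so Lemma \ref{lem-div} applies to \eqref{G} with $\lambda=\nu$. Together with \eqref{GH}, it gives
$$
\frac{H(\tau)}{\Pi_\kappa(\tau)}=\int_0^1(1-\tau)^{-(\nu+\sigma)}(1-t\tau)^{-(2-\nu)}\,\omega(t)\,dt,\qquad\omega\ge0 .
$$
If $\nu<2$, apply \eqref{feyn} with $U=1-\tau$, $V=1-t\tau$, $r=\nu+\sigma$ and $s=2-\nu$. A convex combination of $U$ and $V$ has the form $1-v\tau$ with $v\in[0,1]$. Hence
$$
\frac{H(\tau)}{\Pi_\kappa(\tau)}=\int_{[0,1]}(1-v\tau)^{-\sigma-2}\,d\mathfrak r(v)
$$
for a finite positive measure $\mathfrak r$. If $\nu=2$, the same formula holds with $\mathfrak r$ a multiple of $\delta_1$. Thus $d_k=\frac{(\sigma+2)_k}{k!}\int v^k\,d\mathfrak r$, and \eqref{Nk} yields
\begin{equation}\label{ma}
m_k=\frac{\Gamma(k+c)}{\Gamma(\sigma+2)\,\Gamma(k+c+\nu+2)}\int v^k\,d\mathfrak r(v).
\end{equation}
By \eqref{beta}, the first factor is a positive multiple of the $k$th moment of $\beta_{c,\nu+2}$.

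Assume (b). By \eqref{GH} we have $H(\kappa)=0$, so Lemma \ref{lem-div} applies to \eqref{H} with $\lambda=-\nu-c$. It gives $d_k=\frac{(\nu+c+2)_k}{k!}\int_0^1t^k\omega(t)\,dt$ with $\omega\ge0$. Since $\sigma+2=c+2-b$,
$$
m_k=\frac{\Gamma(k+c)}{\Gamma(\nu+c+2)\,\Gamma(k+c+2-b)}\int_0^1t^k\omega(t)\,dt .
$$
Here $2-b>0$ because $\gamma>-2$. The first factor is therefore a positive multiple of the $k$th moment of $\beta_{c,2-b}$.

\textbf{Step 2.} Put $w=\frac{C_0}{16}T_\gamma[\fm]$, with $C_0$ from Lemma \ref{lem-layer}. This is a positive measure supported in $\cD$ and homogeneous of degree $\gamma$. By \eqref{moment}, it has the series $\frac{C_0}{16}H/\Pi_\kappa$ in degree $\gamma$. Lemmas \ref{lem-series} and \ref{lem-layer} then show that $P_\kappa(\partial)w=\mu_\gamma$ in $\bR^n\setminus\{0\}$. In particular $w\ne0$.

The measure $\mu_\gamma$ has a smooth density on the smooth hypersurface $\cC$. So it belongs to $W^{-1,t}_{loc}(\bR^n\setminus\{0\})$ for all $1<t<\infty$. Interior elliptic regularity gives $w\in W^{3,t}_{loc}(\bR^n\setminus\{0\})$ for all such $t$. Hence $w$ is a $C^2$ function away from the origin, and \eqref{w} holds. Since $\gamma>2-n/2$, homogeneity shows that $w$, $Dw$ and $D^2w$ are square integrable near the origin. A point is removable for Sobolev functions in dimension $n\ge2$, so $w\in W^{2,2}_{loc}(\bR^n)$.

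\textbf{Step 3.} Let $\varphi\in W^{2,2}_0(\cO)$ satisfy $w+\varphi\ge0$, and extend it by zero. Then $\varphi\ge0$ a.e. in $\{|z|>|y|\}$, so its trace on $\cC$ is nonnegative. Take a smooth function $0\le\chi\le1$ which vanishes near the origin and equals $1$ outside the unit ball, and put $\varphi_\eps=\chi(\cdot/\eps)\varphi$. As $n\ge5$, the Hardy and Rellich inequalities give $|x|^{-1}D\varphi\in L^2$ and $|x|^{-2}\varphi\in L^2$. Therefore $\varphi_\eps\to\varphi$ in $W^{2,2}$. By \eqref{w}, mollification and the trace theorem,
$$
\cE(w,\varphi)=\lim_{\eps\to0}\cE(w,\varphi_\eps)=\lim_{\eps\to0}\int_\cC\varphi_\eps\,d\mu_\gamma\ge0 .
$$
Thus $w$ is a solution in the sense of Definition \ref{def-sol}.
\end{proof}

\subsection{Solutions in closed form}

When $\nu=2$, the function $G$ is a polynomial and the solution is explicit.

\begin{cor}\label{cor-explicit}
Let $p\ge7$ and $q>p-6$. The operator
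$$
P(\partial)=\Delta_y^2-\frac{2(p-6)}{q}\,\Delta_y\Delta_z+\frac{(p-6)(p-4)}{q(q+2)}\,\Delta_z^2
$$
is elliptic, and $w=(|y|^2-|z|^2)_+^3\,|y|^{2-p}$ solves \eqref{OP} with $\psi=0$ in every bounded open set. This solution is unbounded near the origin if $p\ge9$.
\end{cor}

\begin{proof}
Take $\gamma=8-p$. Then $(\mathcal A2)$ holds with $\nu=2$ and $b=\frac p2-3$, and
$$
G(\tau)=1-\frac{2b}c\,\tau+\frac{b(b+1)}{c(c+1)}\,\tau^2 .
$$
The integral in \eqref{G} shows that this polynomial is positive on $\bR$. So it has a non-real zero $\kappa$, and $P$ is a positive multiple of $P_\kappa$. In \eqref{ma} the measure $\mathfrak r$ is a multiple of $\delta_1$, so $\fm$ is a multiple of $t^{c-1}(1-t)^3\,dt$. In the variables $R=|y|^2$ and $t=|z|^2/|y|^2$, Lebesgue measure is a multiple of $R^{n/2-1}t^{c-1}\,dR\,dt$. Hence $T_\gamma[\fm]$ is a positive multiple of $|y|^\gamma(1-|z|^2/|y|^2)_+^3$.
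\end{proof}

\begin{rmk}
The case $p=9$, $q=4$ is example \eqref{ex}, and it can be verified without Section 3. Write $r=|y|$ and $s=|z|$. For $s<r$ we have $w=r^{-1}-3s^2r^{-3}+3s^4r^{-5}-s^6r^{-7}$, and
\begin{align*}
\Delta_y^2w&=72\,r^{-5}-360\,s^2r^{-7},\\
\Delta_y\Delta_zw&=288\,r^{-5}-720\,s^2r^{-7},\\
\Delta_z^2w&=576\,r^{-5}-1152\,s^2r^{-7}.
\end{align*}
The combination with weights $8,-12,5$ vanishes. Across $\cC$ the function $w$ is $C^2$, and its third normal derivative has a positive jump. So $P(\partial)w$ is a positive single layer on $\cC$, and Step 3 above applies.
\end{rmk}

\subsection{General degrees}

\begin{thm}\label{thm-main}
Let $n\ge6$ and $4-\lfloor n/2\rfloor<\gamma<2$. There are a form $P$ satisfying $(\mathcal A1)$ and a function $w\not\equiv0$, homogeneous of degree $\gamma$ and $C^2$ away from the origin, which solves \eqref{OP} with $\psi=0$ in every bounded open subset of $\bR^n$. The operator $P(\partial)$ comes from a uniformly convex quadratic energy.
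\end{thm}

\begin{proof}
Put $j=\lfloor2-\gamma\rfloor$, so that $1<j+\gamma\le2$. The lower bound on $\gamma$ gives $j\le\lfloor n/2\rfloor-3$, that is, $n\ge2j+6$. Choose $p=j+5$ and $q=n-p\ge j+1$. Then $6<p+\gamma\le7$ and $q+\gamma>2$. Hence $(\mathcal A2)$ holds, and $\nu\le\frac32$. Lemma \ref{lem-zero1} provides a non-real zero $\kappa$ of $G$, and case (a) of Proposition \ref{prop-main} provides $w$. The last assertion is Remark \ref{rmk-convex}.
\end{proof}

\begin{cor}\label{cor-main}
Let $\alpha\in(0,1]$. In each of the following cases there is a form $P$ satisfying $(\mathcal A1)$ for which \eqref{OP}, with $\psi=0$ in the unit ball of $\bR^n$, has a solution with the stated property near the origin.

(i) $n\ge6$: the solution is not $C^{1,\alpha}$.

(ii) $n\ge8$: the solution is not $C^{0,\alpha}$.

(iii) $n\ge10$: the solution is unbounded.

(iv) $n\ge6$ and $t>n/(\lfloor n/2\rfloor-1)$: the solution is not in $W^{3,t}$.
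\end{cor}

\begin{proof}
For (i), (ii) and (iii), take $\gamma$ in $(1,1+\alpha)$, $(0,\alpha)$ and $(-1,0)$, respectively. For (iv), take $\gamma$ so close to $4-\lfloor n/2\rfloor$ that $t(3-\gamma)\ge n$. The function $D^3w$ is homogeneous of degree $\gamma-3$, and it is not zero because $P(\partial)w\ne0$. So it is not in $L^t$ near the origin.
\end{proof}

\begin{rmk}
The bound on $t$ in (iv) tends to $2$ as $n\to\infty$. Hence $2$ is the largest exponent $t$ for which $W^{3,t}$ regularity can hold for all operators in all dimensions. By Remark \ref{rmk-cyl}, for $n\ge10$ a solution can also be unbounded along a whole plane of dimension $n-10$.
\end{rmk}

\section{Connections with Frehse's theorem and axially symmetric operators}

We first isolate a condition under which the potential-theoretic argument of Frehse \cite{Frehse73} and Caffarelli and Friedman \cite{CF} goes through. The method of Proposition \ref{prop-reg} is theirs.

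Let $n\ge3$, and let $A(\xi)$ be a quadratic form. We denote by $K_A$ the inverse Fourier transform of $A/P$. It is smooth away from the origin and homogeneous of degree $2-n$.

\begin{prop}\label{prop-reg}
Assume $(\mathcal A1)$ and $n\ge3$. If $K_A>0$ on $\bR^n\setminus\{0\}$ for some positive definite $A$, then every solution of \eqref{OP} belongs to $C^{1,1}_{loc}(\cO)$.
\end{prop}

\begin{proof}
After a linear change of variables we may assume $A(\xi)=|\xi|^2$. Write $K=K_A$, and let $K_{ij}$ be the kernel associated with $\xi_i\xi_j$. Then
\begin{equation}\label{Kb}
|K_{ij}(x)|\le C|x|^{2-n}\le C'K(x).
\end{equation}
Nonnegative test functions are admissible in Definition \ref{def-sol}, so $\mu=P(\partial)u$ is a positive Radon measure. Fix balls $B'\Subset B\Subset\cO$, and let $\mu_B$ be the restriction of $\mu$ to $B$. The distribution $\partial_{ij}u+K_{ij}*\mu_B$ is annihilated by $P(\partial)$ in $B$, and is therefore smooth there. Consequently $v=u-\psi\ge0$ satisfies
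$$
-\Delta v=K*\mu_B+f\quad\text{in }B,\qquad f\in L^\infty_{loc}(B).
$$
Locally, $v$ is thus a superharmonic function plus a quadratic polynomial. We use its lower semicontinuous representative. The set $\{v>0\}$ is open, and small test functions of both signs supported in it are admissible. Hence $v=0$ on $B\cap\supp\mu$.

Let $x_0\in\overline{B'}\cap\supp\mu$. For small $r$, let $g_r$ be the Green function of $-\Delta$ in $B_r(x_0)$ with pole at $x_0$. Since $v\ge0$, the Riesz representation gives
$$
0=v(x_0)\ge\int_{B_r(x_0)}g_r\,(K*\mu_B+f)\,dx .
$$
It follows that $\inf_{B_r(x_0)}K*\mu_B\le M$, where $M$ bounds $|f|$ near $\overline{B'}$. By lower semicontinuity, $K*\mu_B(x_0)\le M$.

By \eqref{Kb}, the Newtonian potential of $\mu|_{\overline{B'}}$ is therefore bounded on the support of this measure. A Newtonian potential bounded by a constant on the support of its measure is bounded by the same constant everywhere (see \cite[Theorem 1.10]{Landkof}). Using \eqref{Kb} once more, we conclude that $K_{ij}*\mu_B$, and with it $\partial_{ij}u$, is locally bounded in $B'$.
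\end{proof}

\begin{cor}\label{cor-reg}
Assume $(\mathcal A1)$. Every solution of \eqref{OP} belongs to $C^{1,1}_{loc}(\cO)$ if $n\le3$, or if $P$ is a product of two positive definite quadratic forms.
\end{cor}

\begin{proof}
For $n=3$, the plane wave formula (see \cite{John}) reads
$$
K_A(x)=\frac1{8\pi^2|x|}\int_{\{|\xi|=1,\ \xi\cdot x=0\}}\frac{A(\xi)}{P(\xi)}\,d\cH^1(\xi),
$$
and this is positive for every positive definite $A$. The dimensions $n<3$ reduce to $n=3$ by Remark \ref{rmk-cyl}. If $n\ge3$ and $P=AA'$, then $K_A$ is the fundamental solution of the second-order operator with symbol $A'$, which is positive.
\end{proof}

Now let $x=(y,z)\in\bR^{n-1}\times\bR$, and let $P$ be invariant under the orthogonal transformations of $\eta$. After rescaling $y$ and $z$ separately, we have
\begin{equation}\label{axial}
P(\xi)=|\eta|^4+2\varkappa\,|\eta|^2\zeta^2+\zeta^4,\qquad\varkappa>-1 .
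\end{equation}
This is a product of two positive definite quadratic forms if $\varkappa\ge1$. Otherwise $\varkappa=\cos\theta$ with $\theta\in(0,\pi)$, and the quadratic factors $|\eta|^2+e^{\pm i\theta}\zeta^2$ are not real.

\begin{thm}\label{thm-axial}
Let $P$ be given by \eqref{axial}, and let $\psi\in C^{1,1}_{loc}(\cO)$.

(i) If $\varkappa\ge1$, or if $\varkappa=\cos\theta$ and $(n-1)\theta<2\pi$, then every solution of \eqref{OP} belongs to $C^{1,1}_{loc}(\cO)$.

(ii) If $\varkappa=\cos\theta$ and $(n-3)\theta>2\pi$, then \eqref{OP} with $\psi=0$ has, in the unit ball, a nontrivial solution homogeneous of some degree $\gamma\in(1,2)$. This solution is not $C^{1,1}$ near the origin.

\noindent In particular, $C^{1,1}$ regularity holds for \eqref{axial} in all dimensions if and only if $\varkappa\ge1$.
\end{thm}

\begin{proof}
(i) By Corollary \ref{cor-reg}, we may assume that $n\ge4$ and $\varkappa=\cos\theta$. Since $(n-1)\theta<2\pi$, we can choose $\phi$ with
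$$
\theta-\frac\pi2<\phi<\frac\pi2-\frac{n-3}2\,\theta .
$$
Then $A(\xi)=\cos\phi\,|\eta|^2+\cos(\phi-\theta)\,\zeta^2$ is positive definite, and
$$
\frac{A(\xi)}{P(\xi)}=\re\frac{e^{i\phi}}{|\eta|^2+e^{i\theta}\zeta^2}.
$$
For $\lambda>0$, the inverse Fourier transform of $(|\eta|^2+\lambda\zeta^2)^{-1}$ is $c_n\lambda^{-1/2}(|y|^2+z^2/\lambda)^{(2-n)/2}$ with $c_n>0$. By analytic continuation this holds for all $\lambda\in\bC\setminus(-\infty,0]$. Hence
$$
K_A(x)=c_n\re\Big[e^{i(\phi-\theta/2)}\big(|y|^2+e^{-i\theta}z^2\big)^{(2-n)/2}\Big].
$$
The argument of $|y|^2+e^{-i\theta}z^2$ lies in $[-\theta,0]$. So the argument of the bracket lies in $[\phi-\frac\theta2,\ \phi+\frac{n-3}2\theta]\subset(-\frac\pi2,\frac\pi2)$. Thus $K_A>0$, and Proposition \ref{prop-reg} applies.

(ii) By Remark \ref{rmk-cyl}, it suffices to treat the smallest admissible dimension, which is characterized by
$$
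n-4\le\frac{2\pi}\theta<n-3 .
$$
As $\theta<\pi$, this $n$ is at least $6$. Take $p=n-1$ and $q=1$. Lemma \ref{lem-zero2} gives $\gamma\in(1,2)$ and $\rho>0$ such that $\kappa=-\rho e^{i\theta}$ is a zero of $G$. We have
$$
|\arg(1-\kappa)|<\theta\le\frac{2\pi}{n-4},\qquad\nu+c=\frac{n-4+\gamma}2<\frac{n-2}2\le n-4 .
$$
So condition (b) of Proposition \ref{prop-main} holds. We obtain a nontrivial solution $w$ of degree $\gamma$ for
$$
P_\kappa(\xi)=\rho^2|\eta|^4+2\rho\cos\theta\,|\eta|^2\zeta^2+\zeta^4 .
$$
The function $w(\sqrt\rho\,y,z)$ is then a solution for \eqref{axial}.
\end{proof}

\begin{cor}
Let $a>0$. For the operator $\Delta^2+a\,\partial_{x_n}^4$, all solutions of \eqref{OP} are $C^{1,1}_{loc}$ if $(n-1)\arctan\sqrt a<2\pi$. There is a solution with zero obstacle which is not $C^{1,1}_{loc}$ if $(n-3)\arctan\sqrt a>2\pi$.
\end{cor}

\begin{proof}
Rescaling $x_n$ brings the symbol to the form \eqref{axial} with $\varkappa=(1+a)^{-1/2}$, that is, with $\theta=\arctan\sqrt a$.
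\end{proof}

\begin{rmk}
We do not determine the least dimensions in which the singularities occur. For general $P$, the $C^{1,1}$ property is true for $n\le3$ and false for $n\ge6$, and we leave $n=4,5$ undecided. Unbounded solutions exist for $n\ge10$, and we do not know whether they exist for $6\le n\le9$. For a given $\theta$, Theorem \ref{thm-axial} decides every dimension except the two or three with $1+2\pi/\theta\le n\le3+2\pi/\theta$.
\end{rmk}

\end{document}
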